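\documentclass[aop]{imsart}

\RequirePackage{amsthm,amsmath,amsfonts,amssymb}
\RequirePackage[numbers]{natbib}
\RequirePackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\startlocaldefs
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pl}{\mathbf{P}^{1}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\no}[1]{\left\Vert #1\right\Vert}
\endlocaldefs

\begin{document}

\begin{frontmatter}
\title{Invariant Measures for Smooth Actions of Thompson's Group and of Product Groups}
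\author{Claude}
\date{Autonomous unpublished manuscript}
\runtitle{Invariant Measures for Smooth Actions}

\begin{abstract}
We prove that every action of Thompson's group $F$ on a compact manifold, by diffeomorphisms or merely by bi-Lipschitz homeomorphisms, preserves a probability measure. The same is true for every group of piecewise projective homeomorphisms of the circle that has no non-Abelian free subgroup. This establishes, for these groups and in every dimension, the alternative between free subgroups and invariant measures conjectured by Ghys. We further show that if $F$ acts on a compact metric space with no invariant measure, then each of its non-trivial elements has infinite topological entropy. Finally, among finitely many pairwise commuting groups of $C^{1}$ diffeomorphisms of a compact $d$-manifold, all but at most $d$ have a common invariant measure, and this bound is sharp.
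\end{abstract}
\end{frontmatter}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

Let $G$ be a group acting by homeomorphisms on a compact metric space $X$. We say that $G$ {\it preserves a measure} if there is a $G$-invariant Borel probability measure on $X$. A countable group is amenable exactly when it preserves a measure in all such actions. However, the actions that witness non-amenability may be far from smooth.

Ghys conjectured the following dynamical form of the Tits alternative (see the survey \cite{fisher}): {\it a finitely generated group of diffeomorphisms of a compact manifold either contains a non-Abelian free subgroup or preserves a measure.} Margulis proved this for the circle, even for homeomorphisms \cite{margulis}. Versions for Cantor subsets of the line are due to Hurtado \& Militon \cite{hurtadomiliton} and to Malicet \& Militon \cite{malicetmiliton}.

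The conjecture has content only for non-amenable groups without free subgroups, and the most concrete such groups act on the line. A homeomorphism of the projective line $\Pl=\R\cup\{\infty\}$ is {\it piecewise projective} if $\Pl$ is a finite union of closed arcs on each of which it agrees with an element of $\mathrm{PSL}_{2}(\R)$. Let $H$ be the group of piecewise projective homeomorphisms that fix $\infty$. Extending a theorem of Brin \& Squier \cite{brinsquier}, Monod showed that $H$ has no non-Abelian free subgroup, and he found many non-amenable subgroups of $H$ \cite{monod2013}. Lodha \& Moore found a finitely presented one \cite{lodhamoore}.

The group $H$ also contains Thompson's group $F$, which consists of the piecewise linear increasing homeomorphisms of $[0,1]$ with finitely many breakpoints, all dyadic, and with slopes in $2^{\Z}$ (see \cite{cfp}). This group acts faithfully by $C^{\infty}$ diffeomorphisms \cite{ghyssergiescu}, and it was recently shown to be non-amenable \cite{openai} (see also \cite{kimlodha}). Thus $F$ has actions on compact metric spaces that preserve no measure, and one such action by diffeomorphisms would refute the conjecture. To our knowledge this possibility had been excluded only in dimension one. Our first result excludes it in all dimensions, for this entire class of groups.

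\begin{theorem}
\label{Theorem: Main}
Let $G$ be a group of piecewise projective homeomorphisms of $\Pl$ with no non-Abelian free subgroup; for instance, let $G$ be any subgroup of $H$. Then $G$ preserves a measure in every action by bi-Lipschitz homeomorphisms of a compact manifold. More generally, $G$ preserves a measure in every action on a compact metric space in which each element has finite topological entropy.
\end{theorem}

The algebraic feature behind Theorem \ref{Theorem: Main} is an abundance of commuting conjugates. This was exploited by Kotschick \cite{kotschick} for stable commutator length and by Monod \cite{monod2022} for bounded cohomology. Monod proved that $F$ and the wreath products $\Gamma\wr\Z$ have vanishing bounded cohomology with coefficients in separable dual modules, as amenable groups do. The space of measures on a manifold is not separable, so this does not supply invariant measures. The following theorem does, under an assumption on a single element.

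\begin{theorem}
\label{Theorem: Entropy}
Let $\Gamma$ be a group of homeomorphisms of a compact metric space $X$, and let $t$ be a homeomorphism of $X$ such that the groups $t^{m}\Gamma t^{-m}$, $m\in\Z$, commute pairwise. If $\htop(t)<\infty$, then the group generated by $\Gamma$ and $t$ preserves a measure.
\end{theorem}

\begin{corollary}
\label{Corollary: Thompson}
If $F$ acts on a compact metric space and preserves no measure, then every element of $F$ other than the identity has infinite topological entropy.
\end{corollary}

For differentiable actions much less is needed. Brown, Rodriguez Hertz \& Wang \cite{brhw} proved that a lattice in a simple Lie group of higher rank preserves a measure whenever it acts smoothly on a compact manifold whose dimension is less than the rank; see \cite{bdz} for $C^{1}$ actions. We prove an analogue for arbitrary abstract groups, in which the rank is replaced by the number of commuting factors. The factors need not be conjugate, and no assumption is made on their algebraic structure.

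\begin{theorem}
\label{Theorem: Products}
Let $\Gamma_{1},\dotsc,\Gamma_{k}$ be pairwise commuting groups of $C^{1}$ diffeomorphisms of a compact manifold $M$ of dimension $d\geq1$. Then there is a probability measure on $M$ that is invariant under all but at most $d$ of these groups.
\end{theorem}

The bound $d$ is attained on the $d$-torus. For Lipschitz actions on general compact metric spaces the dimension alone gives no bound (see Section \ref{Section: Examples}), but a finiteness statement survives.

\begin{theorem}
\label{Theorem: Lipschitz}
Let $X$ be a compact metric space of finite upper box dimension, and let $\Gamma$ be a group of bi-Lipschitz homeomorphisms of $X$. If for every $k$ the group $\Gamma$ has $k$ pairwise commuting conjugates by bi-Lipschitz homeomorphisms of $X$, then $\Gamma$ preserves a measure.
\end{theorem}

\begin{remark}
Ghys' conjecture for arbitrary groups is not decided here. Theorem \ref{Theorem: Main} proves it for all groups of diffeomorphisms that are abstractly isomorphic to a group of piecewise projective homeomorphisms of $\Pl$, with no restriction on the manifold. The non-amenability results quoted above are not used in any proof.
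\end{remark}

\subsection*{About the proofs}

Suppose that $\Gamma$ preserves no measure, and let $\gamma$ be the product of $n$ independent random elements of a suitable finite subset of $\Gamma$. Then the point $\gamma y$ reveals a linear amount of information about these elements, whatever the point $y$ is. This is the phenomenon that Furstenberg entropy measures. We need it uniformly in $y$ and at a finite resolution, so we express it by continuous functions with bounded exponential moments, which we call {\it tests}. See Section \ref{Section: Tests}.

Now apply independent random elements of $k$ commuting conjugates of $\Gamma$ to one point. Each of these elements can be regarded as the last one applied, so the resulting point reveals information about all $k$ of them. Finite entropy and finite dimension each limit the information that one point can carry, and this gives Theorems \ref{Theorem: Entropy} and \ref{Theorem: Lipschitz}. Theorem \ref{Theorem: Main} then follows from a displacement lemma of the kind used by Brin \& Squier \cite{brinsquier} and Calegari \cite{calegari}. The passage from a subgroup with commuting conjugates to the whole group follows Monod \cite{monod2022}.

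For Theorem \ref{Theorem: Products} we form a $\Z^{k}$-action out of $k$ independent random walks and move in a direction on which all the Lyapunov functionals vanish. This strategy is taken from \cite{brhw}. The independence obtained in Proposition \ref{Proposition: Independence} is a form of the invariance principle of Ledrappier \cite{ledrappier} and Avila \& Viana \cite{avilaviana}. We give a direct proof of it, again by means of tests.

\subsection*{Notations and general settings}

Groups carry no topology, and actions need not be faithful. Two groups {\it commute} if every element of one commutes with every element of the other. We write $e$ for the identity, $G'$ for the commutator subgroup of $G$, and $G''=(G')'$.

Throughout, $X$ is a non-empty compact metric space with metric $\rho$. The set $\mathrm{Prob}(X)$ of Borel probability measures on $X$ has the weak-$*$ topology, and $\mathrm{Prob}(X)^{G}$ is its subset of $G$-invariant measures. A compact manifold may have boundary, and is given a Riemannian metric.

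An {\it $r$-net} is a subset of $X$ that comes within distance $r$ of every point. If $N(r)$ is the least size of an $r$-net, the {\it upper box dimension} of $X$ is $\limsup_{r\to0}\log N(r)/\log(1/r)$. A compact $d$-manifold satisfies $N(r)\leq Cr^{-d}$ for some $C$ and all $r\leq1$.

A set $E\subset X$ is {\it $(k,\delta)$-spanning} for $t:X\to X$ if for every $x$ there is $z\in E$ with $\rho(t^{m}x,t^{m}z)\leq\delta$ for $0\leq m<k$. If $N_{t}(k,\delta)$ is the least size of such a set, then
$$\htop(t)=\sup_{\delta>0}\,\limsup_{k\to\infty}\frac{1}{k}\log N_{t}(k,\delta).$$
If $t$ is $L$-Lipschitz with $L\geq1$, every $\delta L^{-k}$-net is $(k,\delta)$-spanning. Hence Lipschitz maps of compact manifolds have finite topological entropy.

\section{Tests of non-invariance}
\label{Section: Tests}

\subsection{Preliminaries}

We record the standard ways in which an invariant measure passes from one group to another.

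\begin{lemma}
\label{Lemma: Permanence}
Let $G$ act on $X$ by homeomorphisms.
\begin{enumerate}
\item If every finitely generated subgroup of $G$ preserves a measure, then so does $G$.
\item If a subgroup of $G$ preserves a measure, then so does each of its conjugates.
\item If a normal subgroup $N$ preserves a measure and $G/N$ is amenable, then $G$ preserves a measure.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the compact sets $\mathrm{Prob}(X)^{\Gamma}$, with $\Gamma$ finitely generated, have the finite intersection property. For (2), if $\nu$ is $\Gamma$-invariant then $g_{*}\nu$ is $g\Gamma g^{-1}$-invariant. For (3), the amenable group $G/N$ acts affinely on the non-empty compact convex set $\mathrm{Prob}(X)^{N}$, so it has a fixed point there.
\end{proof}

\begin{definition}[Test]
Let $S$ be a non-empty finite set. A {\it test over $S$} is a continuous function $\varphi:S\times X\to\R$ such that
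$$\frac{1}{|S|}\sum_{s\in S}\exp\varphi(s,x)\leq1\quad\text{for every }x\in X.$$
\end{definition}

A test has non-positive mean when $s$ is uniform and independent of $x$, so a positive mean detects dependence. The next two lemmas are the usual ingredients of the exponential moment method.

\begin{lemma}
\label{Lemma: Centered}
Let $\psi:S\times X\to[-1,1]$ be continuous with $\sum_{s\in S}\psi(s,x)=0$ for every $x$, and let $0<b\leq1$. Then
$$\varphi=\frac{b}{2}\,\psi-\frac{b^{2}}{4}$$
is a test with $|\varphi|\leq1$. If a probability measure on $S\times X$ gives $\psi$ mean at least $b$, then it gives $\varphi$ mean at least $b^{2}/4$.
\end{lemma}

\begin{proof}
Since $\exp u\leq1+u+u^{2}$ for $|u|\leq1$, the average of $\exp(b\psi(s,x)/2)$ over $s$ is at most $1+b^{2}/4\leq\exp(b^{2}/4)$. The other assertions are immediate.
\end{proof}

\begin{lemma}
\label{Lemma: Maximum}
Let $E$ be a non-empty finite set and let $(\Phi_{z})_{z\in E}$ be bounded random variables with $\E\exp\Phi_{z}\leq1$. Then
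$$\E\max_{z\in E}\Phi_{z}\leq\log|E|\qquad\text{and}\qquad\E\max_{z\in E}\Phi_{z}^{+}\leq\log\left(1+|E|\right).$$
\end{lemma}

\begin{proof}
We have $\max_{z}\Phi_{z}\leq\log\sum_{z}\exp\Phi_{z}$, so the first bound follows from Jensen's inequality. For the second, add the constant $0$ to the family.
\end{proof}

\subsection{Existence and amplification}

The next proposition starts from the classical Hahn--Banach criterion for an invariant measure.

\begin{proposition}
\label{Proposition: Test}
Let $\Gamma$ be a group of homeomorphisms of $X$ that preserves no measure. There are a finite set $S\subset\Gamma$, a constant $c>0$ and a test $\varphi$ over $S$, Lipschitz in the second variable, such that
\begin{equation}
\label{eq: gain}
\frac{1}{|S|}\sum_{s\in S}\varphi(s,sy)\geq c\quad\text{for every }y\in X.
\end{equation}
\end{proposition}

\begin{proof}
Let $V\subset C(X,\R)$ be the linear span of the functions $f\circ\gamma-f$, with $f$ Lipschitz and $\gamma\in\Gamma$. Suppose that $V$ is disjoint from the open convex cone of strictly positive functions. Then some continuous linear functional vanishes on $V$ and is positive on this cone. After normalization it is a probability measure, and it is $\Gamma$-invariant because Lipschitz functions are dense in $C(X,\R)$. This is contrary to the assumption.

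Hence there are distinct $\gamma_{1},\dotsc,\gamma_{r}\in\Gamma\setminus\{e\}$ and Lipschitz functions $f_{1},\dotsc,f_{r}$ with $\sum_{j}(f_{j}\circ\gamma_{j}-f_{j})>0$ everywhere. Put $S=\{e,\gamma_{1},\dotsc,\gamma_{r}\}$ and
$$\psi(\gamma_{j},\cdot)=f_{j},\qquad\psi(e,\cdot)=-\sum_{j=1}^{r}f_{j}.$$
After multiplying all the $f_{j}$ by a small positive constant we have $|\psi|\leq1$. Moreover $\sum_{s}\psi(s,x)=0$ for every $x$, and by compactness there is $b\in(0,1]$ with
$$\frac{1}{|S|}\sum_{s\in S}\psi(s,sy)=\frac{1}{|S|}\sum_{j=1}^{r}\left(f_{j}(\gamma_{j}y)-f_{j}(y)\right)\geq b\quad\text{for every }y.$$
Lemma \ref{Lemma: Centered} gives the required test, with $c=b^{2}/4$.
\end{proof}

For the rest of this section fix $\Gamma$, $S$, $c$ and $\varphi$ as in Proposition \ref{Proposition: Test}. For a word $w=(s_{1},\dotsc,s_{n})\in S^{n}$ write $[w]=s_{1}\dotsm s_{n}$ and define
\begin{equation}
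\label{eq: amplified}
\varphi_{n}(w,x)=\sum_{j=1}^{n}\varphi\left(s_{j},(s_{1}\dotsm s_{j-1})^{-1}x\right).
\end{equation}

\begin{lemma}
\label{Lemma: Amplification}
The function $\varphi_{n}$ is a test over $S^{n}$, and
$$\frac{1}{|S|^{n}}\sum_{w\in S^{n}}\varphi_{n}(w,[w]y)\geq nc\quad\text{for every }y\in X.$$
\end{lemma}

\begin{proof}
Fix $x$. The $j$-th term in \eqref{eq: amplified} depends only on $s_{1},\dotsc,s_{j}$, and its second argument does not depend on $s_{j}$. Averaging $\exp\varphi_{n}(w,x)$ over $s_{n}$, then over $s_{n-1}$, and so on, shows that $\varphi_{n}$ is a test.

For $x=[w]y$ the $j$-th term equals $\varphi(s_{j},s_{j}y_{j})$, where $y_{j}=s_{j+1}\dotsm s_{n}y$ does not depend on $s_{j}$. By \eqref{eq: gain} its average over $s_{j}$ is at least $c$.
\end{proof}

\subsection{A counting inequality}

Both Theorem \ref{Theorem: Entropy} and Theorem \ref{Theorem: Lipschitz} rest on the following estimate.

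\begin{proposition}
\label{Proposition: Counting}
Let $g_{1},\dotsc,g_{k}$ be homeomorphisms of $X$ such that the groups $g_{m}^{-1}\Gamma g_{m}$ commute pairwise, and let $n\geq1$. Let $E\subset X$ be a finite set such that for every $x\in X$ there is $z\in E$ with
\begin{equation}
\label{eq: resolution}
\left|\varphi_{n}(w,g_{m}x)-\varphi_{n}(w,g_{m}z)\right|\leq1\quad\text{for all }w\in S^{n}\text{ and }1\leq m\leq k.
\end{equation}
Then $\log|E|\geq k(nc-1)$.
\end{proposition}

\begin{proof}
Let $w_{1},\dotsc,w_{k}$ be independent and uniform in $S^{n}$, and consider the random function
$$\Phi(z)=\sum_{m=1}^{k}\varphi_{n}(w_{m},g_{m}z),\quad z\in X.$$
By independence and Lemma \ref{Lemma: Amplification}, $\E\exp\Phi(z)\leq1$ for each deterministic point $z$.

Fix $x_{0}\in X$. Put $a_{m}=g_{m}^{-1}[w_{m}]g_{m}$ and consider the random point $x=a_{1}\dotsm a_{k}x_{0}$. The maps $a_{m}$ commute, so for each $m$ we may move $a_{m}$ to the front. This gives
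$$g_{m}x=[w_{m}]y_{m},\qquad\text{where }\,y_{m}=g_{m}\Big(\prod_{l\neq m}a_{l}\Big)x_{0}.$$
The point $y_{m}$ is independent of $w_{m}$. Hence $\E\varphi_{n}(w_{m},g_{m}x)\geq nc$ by Lemma \ref{Lemma: Amplification}, and $\E\Phi(x)\geq knc$.

On the other hand, \eqref{eq: resolution} gives $\Phi(x)\leq k+\max_{z\in E}\Phi(z)$. Taking expectations and using Lemma \ref{Lemma: Maximum}, we get $knc\leq k+\log|E|$.
\end{proof}

\section{Groups with commuting conjugates}

\subsection{Finite entropy}

\begin{proof}[Proof of Theorem \ref{Theorem: Entropy}]
We first show that $\Gamma$ preserves a measure. If it does not, let $S$, $c$ and $\varphi_{n}$ be as in Section \ref{Section: Tests}. Fix $n$, and choose $\delta>0$ such that
$$\rho(x,z)\leq\delta\implies\left|\varphi_{n}(w,x)-\varphi_{n}(w,z)\right|\leq1\text{ for all }w\in S^{n}.$$
For any $k$ take $g_{m}=t^{m-1}$, $1\leq m\leq k$. Every finite $(k,\delta)$-spanning set then satisfies \eqref{eq: resolution}, so Proposition \ref{Proposition: Counting} gives $\log N_{t}(k,\delta)\geq k(nc-1)$. As $\delta$ does not depend on $k$, we obtain $\htop(t)\geq nc-1$. This holds for every $n$, which contradicts $\htop(t)<\infty$.

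For $r\geq1$ let $\Delta_{r}$ be the group generated by $t^{m}\Gamma t^{-m}$, $0\leq m<r$. Its conjugates by the powers of $t^{r}$ commute pairwise, and $\htop(t^{r})=r\htop(t)<\infty$. By the previous paragraph $\Delta_{r}$ preserves a measure.

Let $N$ be the group generated by all the $t^{m}\Gamma t^{-m}$, $m\in\Z$. Every finitely generated subgroup of $N$ lies in a conjugate of some $\Delta_{r}$, and $N$ is normal in $\langle\Gamma,t\rangle$ with cyclic quotient. Lemma \ref{Lemma: Permanence} completes the proof.
\end{proof}

\subsection{Finite dimension}

\begin{proof}[Proof of Theorem \ref{Theorem: Lipschitz}]
Let $D$ be the upper box dimension of $X$. Suppose that $\Gamma$ preserves no measure, and let $S$, $c$ and $\varphi$ be as in Proposition \ref{Proposition: Test}. Choose $A\geq1$ and $L\geq2$ such that, for every $s\in S$, the function $\varphi(s,\cdot)$ is $A$-Lipschitz and the map $s^{-1}$ is $L$-Lipschitz. By \eqref{eq: amplified}, each $\varphi_{n}(w,\cdot)$ is Lipschitz with constant $A(1+L+\dotsb+L^{n-1})\leq AL^{n}$.

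Let $g_{1},\dotsc,g_{k}$ be bi-Lipschitz homeomorphisms for which the groups $g_{m}^{-1}\Gamma g_{m}$ commute pairwise, and let $B$ be a common Lipschitz constant for them. Every finite $(ABL^{n})^{-1}$-net satisfies \eqref{eq: resolution}. By Proposition \ref{Proposition: Counting},
$$k(nc-1)\leq\log N\left((ABL^{n})^{-1}\right).$$
Dividing by $n$ and letting $n\to\infty$ gives $kc\leq D\log L$. The constants $c$, $D$ and $L$ do not depend on the maps $g_{m}$. Thus $k$ is bounded, contrary to the assumption.
\end{proof}

\section{Piecewise projective groups}

We regard $H$ as a group of increasing homeomorphisms of $\R$. For subsets of $\R$ we write $K<K'$ if every point of $K$ is smaller than every point of $K'$. Variants of the next two lemmas appear in \cite{brinsquier,calegari,monod2013}; we include proofs of the forms that we need.

\begin{lemma}
\label{Lemma: Displacement}
Let a group $G$ act on each of the open intervals $I_{1},\dotsc,I_{r}$ by increasing homeomorphisms, with no global fixed point in any of them. Let $K_{j}\subset I_{j}$ be compact intervals. Then there is $t\in G$ with $tK_{j}\cap K_{j}=\emptyset$ for all $j$.
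\end{lemma}

\begin{proof}
The orbit of $\min K_{r}$ has no upper bound in $I_{r}$, since its supremum would be a global fixed point. So there is $h\in G$ with $hK_{r}>K_{r}$. This proves the case $r=1$.

For $r>1$ we use induction. Let $L_{j}$ be the convex hull of $K_{j}\cup hK_{j}$, and choose $g\in G$ with $gL_{j}\cap L_{j}=\emptyset$ for all $j<r$. For such $j$ we have $gK_{j}\cap hK_{j}=\emptyset$ and $ghK_{j}\cap K_{j}=\emptyset$. That is, both $h^{-1}g$ and $gh$ move $K_{j}$ off itself.

If $gK_{r}\cap hK_{r}=\emptyset$, take $t=h^{-1}g$. Otherwise pick $y\in gK_{r}\cap hK_{r}$. Since $g$ is increasing, $ghK_{r}>gK_{r}$, and therefore $ghK_{r}>\{y\}>K_{r}$. In this case take $t=gh$.
\end{proof}

\begin{lemma}
\label{Lemma: Conjugates}
Let $G\leq H$ and $\Gamma\leq G''$ be finitely generated. Then there is $t\in G$ such that the groups $t^{m}\Gamma t^{-m}$, $m\in\Z$, commute pairwise.
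\end{lemma}

\begin{proof}
We may assume that $G$ is non-trivial. The fixed set of an element of $H$ is a finite union of points and closed intervals, hence so is the common fixed set of the generators of $G$. Its complement in $\R$ is a union of finitely many disjoint open intervals $I_{1},\dotsc,I_{r}$. Each $I_{j}$ is $G$-invariant and contains no global fixed point.

Let $a\in\Pl$ be an end of $I_{j}$. On the part of $I_{j}$ near this end, every $g\in G$ agrees with a unique element of the stabilizer of $a$ in $\mathrm{PSL}_{2}(\R)$. This defines a homomorphism from $G$ to a metabelian group. Thus every element of $G''$ is the identity near both ends of every $I_{j}$. Since $\Gamma$ is finitely generated, there are compact intervals $K_{j}\subset I_{j}$ such that $\Gamma$ is the identity outside $K=K_{1}\cup\dotsb\cup K_{r}$.

Take $t$ from Lemma \ref{Lemma: Displacement}. For each $j$ either $tK_{j}>K_{j}$ or $tK_{j}<K_{j}$. As $t$ is increasing, the sets $t^{m}K$, $m\in\Z$, are pairwise disjoint. The group $t^{m}\Gamma t^{-m}$ is supported in $t^{m}K$, so these groups commute.
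\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: Main}]
It suffices to prove the second assertion, so let $G$ act on $X$ with every element of finite topological entropy.

Assume first that $G\leq H$. By Lemma \ref{Lemma: Permanence} we may take $G$ to be finitely generated. By Lemma \ref{Lemma: Conjugates} and Theorem \ref{Theorem: Entropy}, every finitely generated subgroup of $G''$ preserves a measure on $X$. As $G/G''$ is solvable, Lemma \ref{Lemma: Permanence} shows that $G$ preserves a measure on $X$.

In general we use Margulis' theorem (\cite{margulis}; see \cite[Theorem~2.3.2]{navas}): a group of orientation preserving homeomorphisms of the circle with no non-Abelian free subgroup preserves a probability measure on the circle. Let $\mu$ be such a measure for the defining action of $G$ on $\Pl$. On a group that preserves a measure, the rotation number is a homomorphism to $\R/\Z$ (see \cite{navas}). Let $N\leq G$ be its kernel.

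An element of $N$ has a fixed point on $\Pl$, so all its recurrent points are fixed. By Poincar\'e recurrence it fixes the support of $\mu$ pointwise. Hence $N$ has a global fixed point on $\Pl$, and it is conjugate by an element of $\mathrm{PSL}_{2}(\R)$ to a subgroup of $H$. By the first case $N$ preserves a measure on $X$. Since $G/N$ is Abelian, so does $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Corollary: Thompson}]
Suppose that $t\in F\setminus\{e\}$ acts on $X$ with finite entropy. Choose an interval $J\subset(0,1)$, compact and with distinct dyadic endpoints, such that $tJ\cap J=\emptyset$. Let $F_{J}$ be the group of elements of $F$ supported in $J$. The intervals $t^{m}J$ are pairwise disjoint, so $F_{J}$ preserves a measure on $X$ by Theorem \ref{Theorem: Entropy}.

Elements of $F'$ are the identity near $0$ and $1$, and $F$ acts transitively on increasing pairs of dyadic points of $(0,1)$ (see \cite{cfp}). Thus every finitely generated subgroup of $F'$ is conjugate in $F$ to a subgroup of $F_{J}$. By Lemma \ref{Lemma: Permanence}, $F'$ preserves a measure on $X$, and then so does $F$.
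\end{proof}

\section{Commuting groups of diffeomorphisms}

Let $M$ and $\Gamma_{1},\dotsc,\Gamma_{k}$ be as in Theorem \ref{Theorem: Products}, and fix non-empty finite sets $S_{i}\subset\Gamma_{i}$. We will construct a measure on $M$ that is invariant under all but at most $d$ of the sets $S_{i}$.

\subsection{The suspension}

Let $\Omega=\prod_{i=1}^{k}S_{i}^{\Z}$, and let $\mathbb{P}$ be the measure under which the coordinates $\omega_{i,n}$ are independent and uniform. The group $\Z^{k}$ acts ergodically on $(\Omega,\mathbb{P})$ by $(\sigma^{p}\omega)_{i,n}=\omega_{i,n+p_{i}}$. We write $e_{1},\dotsc,e_{k}$ for the standard basis of $\Z^{k}$. Put
$$g_{i}(n,\omega)=\begin{cases}\omega_{i,n-1}\dotsm\omega_{i,0}&n>0,\\ e&n=0,\\ \omega_{i,n}^{-1}\dotsm\omega_{i,-1}^{-1}&n<0,\end{cases}\qquad\qquad g(p,\omega)=\prod_{i=1}^{k}g_{i}(p_{i},\omega).$$
Because the groups $\Gamma_{i}$ commute, $g(p+p',\omega)=g(p,\sigma^{p'}\omega)g(p',\omega)$. Hence
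$$T^{p}(\omega,x)=\left(\sigma^{p}\omega,g(p,\omega)x\right),\quad p\in\Z^{k},$$
is a continuous action of $\Z^{k}$ on the compact space $\Omega\times M$.

The $T$-invariant probability measures that project to $\mathbb{P}$ form a compact convex set, which is non-empty by the Markov--Kakutani theorem. Fix an extreme point $m$ of this set. Then $m$ is ergodic. Indeed, the normalized restriction of $m$ to an invariant set of positive measure projects to a $\sigma$-invariant measure that is absolutely continuous with respect to $\mathbb{P}$, hence to $\mathbb{P}$ itself. Let $\nu$ be the projection of $m$ to $M$.

Trivialize the tangent bundle by a measurable field of orthonormal frames, and apply Lemma \ref{Lemma: Oseledets} of the Appendix to the cocycle $D_{x}g(p,\omega)$. We obtain linear functionals $\chi_{1},\dotsc,\chi_{r}$ on $\R^{k}$, with $r\leq d$, such that
\begin{equation}
\label{eq: Lyapunov}
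\limsup_{n\to\infty}\frac{1}{n}\int\log^{+}\no{D_{x}g(np,\omega)}dm\leq\max_{j}\left|\chi_{j}(p)\right|,\quad p\in\Z^{k}.
\end{equation}

\begin{definition}[Neutral index]
An index $i\in\{1,\dotsc,k\}$ is {\it neutral} if there is $v\in\R^{k}$ with $v_{i}=1$ and $\chi_{j}(v)=0$ for all $j$.
\end{definition}

If $i$ is not neutral, the $i$-th coordinate functional vanishes on $\bigcap_{j}\ker\chi_{j}$, so it lies in the span of the $\chi_{j}$. The coordinate functionals are linearly independent. Therefore {\it at most $d$ indices are not neutral}.

\begin{lemma}
\label{Lemma: Slow}
Let $i$ be neutral and let $\epsilon>0$. There is $q\in\Z^{k}$ with $q_{i}\geq1/\epsilon$ such that, for both signs,
$$\int\log^{+}\no{D_{x}g(\pm q,\omega)}dm\leq\epsilon q_{i}.$$
\end{lemma}

\begin{proof}
Let $v$ be as in the definition and put $C=\max_{j}\sum_{l}|\chi_{j}(e_{l})|$. Take an integer $a\geq(C+1)/\epsilon$, and take $p\in\Z^{k}$ with $p_{i}=a$ and $|p_{l}-av_{l}|\leq1$ for all $l$. Then $|\chi_{j}(\pm p)|\leq C$ for all $j$. By \eqref{eq: Lyapunov}, for $q=np$ with $n$ large, both integrals are at most $n(C+1)\leq\epsilon na=\epsilon q_{i}$.
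\end{proof}

\subsection{Independence in a neutral direction}

\begin{proposition}
\label{Proposition: Independence}
Let $i$ be neutral and let $(\omega,x)$ have distribution $m$. Then $x$ is independent of $\omega_{i,0}$, and $x$ is independent of $\omega_{i,-1}$.
\end{proposition}

\begin{proof}
We treat the two cases together. Let either $\kappa=1$ and $\xi(\omega)=\omega_{i,0}$, or $\kappa=-1$ and $\xi(\omega)=\omega_{i,-1}$. Suppose that $x$ and $\xi(\omega)$ are not independent. Since $\xi$ is uniform on $S_{i}$, there are $s_{0}\in S_{i}$ and a continuous $f:M\to[-1,1]$ such that
$$\psi(s,x)=\left(1_{\{s=s_{0}\}}-|S_{i}|^{-1}\right)f(x)$$
satisfies $\int\psi(\xi(\omega),x)\,dm>0$. Lemma \ref{Lemma: Centered} gives a test $\varphi$ over $S_{i}$, with $|\varphi|\leq1$, for which the function $\Theta(\omega,x)=\varphi(\xi(\omega),x)$ has
$$c:=\int\Theta\,dm>0.$$
Fix $0<\epsilon<c^{2}/(16d)$ and take $q$ from Lemma \ref{Lemma: Slow}. For $n\geq1$ define
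$$\Phi_{n}=\sum_{l=0}^{n-1}\sum_{a=0}^{q_{i}-1}\Theta\circ T^{\kappa(lq+ae_{i})}.$$
As $m$ is invariant,
\begin{equation}
\label{eq: mean}
\int\Phi_{n}\,dm=cnq_{i}.
\end{equation}

We first claim that
\begin{equation}
\label{eq: exponential}
\int\exp\Phi_{n}(\omega,z)\,d\mathbb{P}(\omega)\leq1\quad\text{for every }z\in M.
\end{equation}
Index the terms of $\Phi_{n}$ by $u=lq_{i}+a$, which runs once through $0,\dotsc,nq_{i}-1$. Put $\xi_{u}=\omega_{i,u}$ if $\kappa=1$, and $\xi_{u}=\omega_{i,-u-1}$ if $\kappa=-1$. The $u$-th term is $\varphi(\xi_{u},g(p,\omega)z)$, where $p=\kappa(lq+ae_{i})$ has $p_{i}=\kappa u$. The map $g(p,\omega)$ depends only on $\xi_{0},\dotsc,\xi_{u-1}$ and on the coordinates $\omega_{j,\cdot}$ with $j\neq i$. Integrating out the variables $\xi_{u}$ in decreasing order of $u$ proves \eqref{eq: exponential}.

Next we compare a typical point with a nearby point of a net. Put
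$$R(\omega,x)=1+\log^{+}\no{D_{x}g(\kappa q,\omega)},\qquad\text{so that}\qquad\int R\,dm\leq1+\epsilon q_{i}\leq2\epsilon q_{i}.$$
Only finitely many $C^{1}$ diffeomorphisms occur as $g(\kappa q,\omega)$ or as $g(\kappa ae_{i},\omega)$ with $0\leq a<q_{i}$. By uniform continuity and the mean value inequality, there is $\delta\in(0,1)$ such that for all $\omega$ and all $x,y$ with $\rho(x,y)\leq\delta$,
\begin{align}
\rho\left(g(\kappa q,\omega)x,g(\kappa q,\omega)y\right)&\leq\exp\left(R(\omega,x)\right)\rho(x,y),\label{eq: expansion}\\
\left|\Theta\left(T^{\kappa ae_{i}}(\omega,x)\right)-\Theta\left(T^{\kappa ae_{i}}(\omega,y)\right)\right|&\leq c/4,\qquad0\leq a<q_{i}.\label{eq: oscillation}
\end{align}
Define
$$B_{n}=\Big\{\sum_{l=0}^{n-1}R\circ T^{\kappa lq}>\frac{8\epsilon nq_{i}}{c}\Big\}\qquad\text{and}\qquad r_{n}=\delta\exp\Big(-\frac{8\epsilon nq_{i}}{c}\Big).$$
Markov's inequality gives $m(B_{n})\leq c/4$. Let $E_{n}$ be an $r_{n}$-net in $M$ with $|E_{n}|\leq Cr_{n}^{-d}$, where $C$ depends only on $M$.

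Let $(\omega,x)\notin B_{n}$ and choose $z\in E_{n}$ with $\rho(x,z)\leq r_{n}$. Using \eqref{eq: expansion} and $R\geq0$, induction on $l$ gives
$$\rho\left(g(\kappa lq,\omega)x,g(\kappa lq,\omega)z\right)\leq r_{n}\exp\Big(\sum_{l'<l}R\big(T^{\kappa l'q}(\omega,x)\big)\Big)\leq\delta,\quad0\leq l<n.$$
By \eqref{eq: oscillation} it follows that $\Phi_{n}(\omega,x)\leq\Phi_{n}(\omega,z)+cnq_{i}/4$. On $B_{n}$ we use the trivial bound $\Phi_{n}\leq nq_{i}$. Thus, everywhere on $\Omega\times M$,
$$\Phi_{n}(\omega,x)\leq\max_{z\in E_{n}}\Phi_{n}(\omega,z)^{+}+\frac{cnq_{i}}{4}+nq_{i}1_{B_{n}}(\omega,x).$$
The first term on the right depends only on $\omega$, whose distribution is $\mathbb{P}$. Integrating, and using \eqref{eq: mean}, \eqref{eq: exponential} and Lemma \ref{Lemma: Maximum}, we obtain
$$cnq_{i}\leq\log\left(1+Cr_{n}^{-d}\right)+\frac{cnq_{i}}{2}.$$
Divide by $nq_{i}$ and let $n\to\infty$. The result is $c/2\leq8d\epsilon/c$, which contradicts the choice of $\epsilon$.
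\end{proof}

\begin{proof}[Proof of Theorem \ref{Theorem: Products}]
Let $i$ be neutral, $s\in S_{i}$ and $f\in C(M)$. The map $T^{e_{i}}$ sends $x$ to $\omega_{i,0}x$ and moves $\omega_{i,0}$ to position $-1$. Since it preserves $m$,
$$\int1_{\{\omega_{i,0}=s\}}f(sx)\,dm=\int1_{\{\omega_{i,-1}=s\}}f(x)\,dm.$$
By Proposition \ref{Proposition: Independence} the left side is $|S_{i}|^{-1}\int f\circ s\,d\nu$ and the right side is $|S_{i}|^{-1}\int f\,d\nu$. So $\nu$ is invariant under $S_{i}$ for every neutral $i$, hence for all but at most $d$ indices.

Now suppose that the theorem fails. Then for each $I\subset\{1,\dotsc,k\}$ with $|I|\leq d$, the groups $\Gamma_{i}$, $i\notin I$, have no common invariant measure. By compactness of $\mathrm{Prob}(M)$ the same is true of some finite subsets $S_{i}^{I}\subset\Gamma_{i}$, $i\notin I$. Let $S_{i}$ consist of $e$ and the union of the finitely many sets $S_{i}^{I}$. The measure $\nu$ constructed from these sets $S_{i}$ gives a contradiction.
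\end{proof}

\section{Constructions and examples}
\label{Section: Examples}

\subsection{Further groups}

Theorem \ref{Theorem: Lipschitz} applies to many groups that do contain free subgroups.

\begin{proposition}
Each of the following groups preserves a measure in every action by bi-Lipschitz homeomorphisms of a compact metric space of finite upper box dimension:
\begin{enumerate}
\item the restricted wreath product $\Gamma\wr\Lambda$, for any group $\Gamma$ and any infinite amenable group $\Lambda$;
\item the stable linear group $\bigcup_{n}\mathrm{GL}_{n}(\mathcal{R})$ over any unital ring $\mathcal{R}$, and the stable braid group $\bigcup_{n}\mathrm{Br}_{n}$;
\item the group of compactly supported homeomorphisms of $\R^{n}$, and the group of compactly supported diffeomorphisms of $\R^{n}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), a finitely generated subgroup of $\bigoplus_{\Lambda}\Gamma$ is supported on a finite subset of $\Lambda$, and this subset has infinitely many pairwise disjoint translates. In (2), a finitely generated subgroup involves a finite block of coordinates or strands, and it can be conjugated onto any number of disjoint blocks. In (3), a finitely generated subgroup is supported in a ball, and it can be conjugated into any number of disjoint balls. In each case the subgroup has arbitrarily many pairwise commuting conjugates. Apply Theorem \ref{Theorem: Lipschitz} and Lemma \ref{Lemma: Permanence}.
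\end{proof}

For $C^{1}$ actions, Theorem \ref{Theorem: Products} also gives information at finite stages. For example, if $n\geq(d+1)r$, the standard subgroup $\mathrm{Br}_{r}\leq\mathrm{Br}_{n}$ has $d+1$ pairwise commuting conjugates. So it preserves a measure in every $C^{1}$ action of $\mathrm{Br}_{n}$ on a compact $d$-manifold.

\subsection{Sharpness}

\begin{proposition}
\mbox{}
\begin{enumerate}
\item For every $d\geq1$ there are $d$ pairwise commuting groups of analytic diffeomorphisms of the $d$-torus, none of which preserves a measure.
\item In Theorem \ref{Theorem: Entropy} the assumption $\htop(t)<\infty$ cannot be omitted, even if every element of $\Gamma$ has zero entropy.
\item For every $k$ and $\epsilon>0$ there is a compact metric space of upper box dimension less than $\epsilon$ with $k$ pairwise commuting groups of bi-Lipschitz homeomorphisms, conjugate to each other by isometries, none of which preserves a measure.
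\end{enumerate}
\end{proposition}

\begin{proof}
The group $\Gamma=\mathrm{PSL}_{2}(\Z)$ preserves no measure on $\Pl$. Indeed, a measure that is invariant under a hyperbolic element is carried by its two fixed points, and $\Gamma$ has two hyperbolic elements with no common fixed point.

For (1), let the $i$-th copy of $\Gamma$ act on the $i$-th coordinate of $(\Pl)^{d}$. For (2), let $\Gamma$ act on the zeroth coordinate of $(\Pl)^{\Z}$ and let $t$ be the shift. Each element of $\Gamma$ is then the product of a circle homeomorphism and an identity map, so it has zero entropy. In both cases an invariant measure would project to a $\Gamma$-invariant measure on $\Pl$.

For (3), let $Y$ be the boundary of the free group of rank two, that is, the space of infinite reduced words. Fix $0<a<1$, and give two distinct words the distance $a^{\ell}$, where $\ell$ is the length of their common prefix. The free group acts on $Y$ by bi-Lipschitz homeomorphisms and preserves no measure. Let $k$ copies of it act on the coordinates of $Y^{k}$, with the maximum metric. They are conjugate by permutations of the coordinates. The box dimension of $Y^{k}$ is $k\log3/\log(1/a)$, which is less than $\epsilon$ when $a$ is small.
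\end{proof}

\begin{appendix}

\section*{A lemma on Lyapunov functionals}

The following is a weak form of the multiplicative ergodic theorem for $\Z^{k}$-actions (cf.\ \cite{hu}). We deduce it from the classical two-sided theorem of Oseledets (see \cite{viana}).

\begin{lemma}
\label{Lemma: Oseledets}
Let $T$ be an ergodic measure preserving action of $\Z^{k}$ on a standard probability space $(Z,m)$. Let $A:\Z^{k}\times Z\to\mathrm{GL}_{d}(\R)$ be a measurable cocycle such that $A(p,\cdot)$ is bounded for every $p$. Then there are linear functionals $\chi_{1},\dotsc,\chi_{r}$ on $\R^{k}$, with $r\leq d$, such that
$$\limsup_{n\to\infty}\frac{1}{n}\int\log^{+}\no{A(np,z)}dm\leq\max_{j}\left|\chi_{j}(p)\right|,\quad p\in\Z^{k}.$$
\end{lemma}

\begin{proof}
For $1\leq l\leq k$ and $a\in\R$, let $V_{l}^{a}(z)$ consist of $0$ and of the vectors $v$ for which $\frac{1}{n}\log\no{A(ne_{l},z)v}\to a$ both as $n\to+\infty$ and as $n\to-\infty$. Oseledets' theorem, applied to $T^{e_{l}}$, says that for almost every $z$ these sets are subspaces, depending measurably on $z$, whose direct sum over $a$ is $\R^{d}$. The cocycle identity gives
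$$A(ne_{l},T^{p}z)A(p,z)=A(p,T^{ne_{l}}z)A(ne_{l},z).$$
Since $A(p,\cdot)$ and its inverse are bounded, it follows that $A(p,z)V_{l}^{a}(z)=V_{l}^{a}(T^{p}z)$. By ergodicity, the values of $a$ that occur are almost surely constant.

Applied to the restriction of $A$ to a measurable invariant subbundle, the same theorem shows that this subbundle is the direct sum of its intersections with the $V_{l}^{a}$. Refining successively for $l=1,\dotsc,k$, we obtain an invariant measurable splitting
$$\R^{d}=W_{1}(z)\oplus\dotsb\oplus W_{r}(z)$$
into non-zero subspaces of constant dimensions, and numbers $a_{jl}$ with $W_{j}\subset V_{l}^{a_{jl}}$ for all $j$ and $l$. Put $\chi_{j}(p)=\sum_{l}a_{jl}p_{l}$.

Fix $p$. By considering a basis of $W_{j}(z)$ we see that
$$\frac{1}{n}\log\no{A(np_{l}e_{l},z)|_{W_{j}(z)}}\xrightarrow[n\to\infty]{}a_{jl}p_{l}\quad\text{almost surely}.$$
The matrix $A(np,z)$ is a product of $k$ matrices of the form $A(np_{l}e_{l},T^{p'}z)$, and each $T^{p'}$ preserves $m$. Hence
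$$\frac{1}{n}\log\no{A(np,z)|_{W_{j}(z)}}\leq\chi_{j}(p)+o(1),$$
where $o(1)$ tends to zero in probability. The projections onto the spaces $W_{j}(z)$ have finite norms that do not depend on $n$. Therefore $\frac{1}{n}\log^{+}\no{A(np,z)}\leq\max_{j}|\chi_{j}(p)|+o(1)$ in the same sense. The left side is uniformly bounded, so we may integrate.
\end{proof}

\end{appendix}

\end{document}
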